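\documentclass[11pt, reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{{\mathbb C}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\kk}{{\mathfrak k}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\wt}{\widetilde}
\newcommand{\ad}{\mathop{\rm ad}}
\newcommand{\bb}{{\mathbf b}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\numberwithin{equation}{section}

\begin{document}

\title[Fusion products depend on the parameters]
{Fusion products of irreducible modules depend on the evaluation parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Feigin and Loktev conjectured that the fusion product of finite-dimensional
irreducible modules over a simple Lie algebra is independent of the evaluation
parameters. We disprove this in types $D_r$ $(r\ge4)$, $E_6$, $E_7$ and $E_8$.
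We give four irreducible modules whose fusion product determines the parameters
up to an affine transformation, and eight irreducible modules for which even
the graded character depends on the parameters.
The dual of one weight space is described in terms of polynomials, which we
filter by restriction to diagonals. The resulting character formula contains
the degrees of the syzygies of four polynomials whose roots are the parameters.
\end{abstract}

\maketitle

\section{Introduction}

Let $\g$ be a complex simple Lie algebra, $\g[t]=\g\otimes\C[t]$ its current
algebra, and $V(\lambda)$ the finite-dimensional irreducible $\g$-module of
highest weight $\lambda$. Take dominant weights $\lambda_1,\ldots,\lambda_n$
and pairwise distinct complex numbers $z=(z_1,\ldots,z_n)$.
The current algebra acts on
\[
W=V(\lambda_1)\otimes\cdots\otimes V(\lambda_n),\qquad
y\otimes t^e\mapsto\sum_{a=1}^n z_a^e\,y^{(a)},
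\]
where $y^{(a)}$ is the action of $y\in\g$ on the $a$-th factor.
The product $v$ of the highest weight vectors is cyclic and has weight
$\Lambda=\sum_a\lambda_a$. The degree in $t$ gives a filtration
$F_d=U(\g[t])_{\le d}\,v$ of $W$. The graded $\g[t]$-module
\begin{equation}\label{fusion}
V(\lambda_1)*\cdots*V(\lambda_n)\,(z):=\bigoplus_{d\ge0}F_d/F_{d-1},
\qquad F_{-1}=0,
\end{equation}
is the fusion product of Feigin and Loktev \cite{FL}.
We ask how it depends on $z$.

It was conjectured in \cite{FL} that it does not depend on $z$ at all, and that
fusion is associative, so that \eqref{fusion} can be formed two factors at a
time. Independence of $z$ has been established for $\mathfrak{sl}_2$
\cite{FL,FF}, for fundamental modules of $\mathfrak{sl}_r$ \cite{CL}, and for
various families of Weyl and Demazure modules \cite{FoL,CV}.
For Kirillov--Reshetikhin modules of all types, independence of the graded
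character follows from \cite{AK,DK}, and independence of the module was proved
in \cite{N}. Products of two irreducible modules in rank two are studied in
\cite{BK}. We know of no earlier counterexample for irreducible modules and
their highest weight vectors.

In this paper we show that the conjecture is false whenever the Dynkin diagram
has a trivalent node. Label this node by $0$ and its neighbours by $1,2,3$.
With $\alpha_l$ the simple roots and $\omega_l$ the fundamental weights, put
\begin{gather*}
V_0=V(\omega_0),\quad V_1=V(\omega_2+\omega_3),\quad
V_2=V(\omega_1+\omega_3),\quad V_3=V(\omega_1+\omega_2),\\
\theta=2\alpha_0+\alpha_1+\alpha_2+\alpha_3.
\end{gather*}
For $\g=\mathfrak{so}_8$ these modules have dimensions $28,56,56,56$.
We prove the following.

\begin{enumerate}
\item[(I)] The modules $V_0*V_1*V_2*V_3\,(z)$ for two values of $z$ are
isomorphic if and only if these values differ by an affine transformation of
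$\C$ (Theorem \ref{four}). So the conjecture fails for generic parameters,
and associativity fails as well (Corollary \ref{assoc}).
\item[(II)] Take two copies of each $V_l$, placed at the roots of a quadratic
polynomial $p_l$. The multiplicity of $V(\Lambda-\theta)$ in degree $12$ of the
fusion product is $5$ if $p_0,\ldots,p_3$ lie in a pencil, and $4$ otherwise
(Theorem \ref{eight}).
\end{enumerate}
Both statements come from a description of the weight space of weight
$\Lambda-\theta$, for arbitrary numbers of copies of the $V_l$.

Our method is the one used in \cite{FJMMT} for principal subspaces, which goes
back to \cite{FS}. One describes the dual space by polynomials and introduces
the Gordon filtration, defined by restriction to diagonals. Vanishing
conditions bound each graded piece from above, and explicit matrix elements of
currents show that the bound is attained. This kind of filtration was applied to
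fusion products of Kirillov--Reshetikhin modules in \cite{AK}. In those works
the graded pieces are described by divisibility by fixed products of linear
factors, so their characters can be read off from degrees.

Here one of the pieces is of a different kind. Let us explain why.
Put $X_i=[f_i,f_0]$ and $X_{jk}=[f_j,[f_k,f_0]]$, where the $f_l$ are Chevalley
generators. The highest weight vector of $V_0$ is killed by $f_0^2$, hence by
\[
X_{23}X_1+X_{13}X_2+X_{12}X_3+\cdots,
\]
where the omitted terms turn out to be harmless.
The highest weight vector of $V_i$ is killed by $X_i$.
Let $p_l$ be the polynomial whose roots are the positions of the copies of
$V_l$, and let $g_i(u)$ be the numerator of a matrix element of the product of
currents $X_{jk}(u)X_i(u)$. The two facts above lead to the conditions
\[
p_i\mid g_i\quad(i=1,2,3),\qquad p_0\mid g_1+g_2+g_3 .
\]
This is a problem of Pad\'e type, and the number of its solutions of given
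degree depends on the positions of the roots. The proof consists in showing
that the other pieces do not cancel this dependence.

Section 2 fixes notation and introduces an auxiliary module with a monomial
basis. The functional realization is given in Section 3. In Section 4 we define
the Gordon filtration and obtain the upper bound, and in Section 5 we construct
matrix elements which attain it. The character formula is written down in
Section 6, and (I) and (II) are deduced in Section 7. Section 8 lists what
remains open.

\section{Preliminaries}

\subsection{Notation}

From now on $\g$ is of type $D_r$ $(r\ge4)$, $E_6$, $E_7$ or $E_8$.
We put $I=\{1,2,3\}$, and $j,k$ always denote the two elements of
$I\setminus\{i\}$. Let $\n$ be the subalgebra generated by $f_0,f_1,f_2,f_3$.
It is the negative nilpotent subalgebra of type $D_4$, with basis of root vectors
\[
f_1,\ f_2,\ f_3,\qquad
X_R=\Bigl(\prod_{i\in R}\ad f_i\Bigr)f_0\quad(R\subset I),\qquad f_\theta .
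\]
We write $f_\alpha$ for the member of this basis of weight $-\alpha$.
The elements $f_1,f_2,f_3$ commute, and
\begin{equation}\label{brackets}
[X_R,X_{R'}]=0\quad(R'\ne I\setminus R),\qquad
[X_R,X_{I\setminus R}]\in\C f_\theta .
\end{equation}

Let $W$ be the tensor product of $m_l$ copies of $V_l$ for $l=0,1,2,3$, where
$m_0\ge1$ and $m_1,m_2,m_3\ge0$. Denote by $Z_l$ the set of parameters attached
to the copies of $V_l$, and put
\begin{gather*}
p_l(u)=\prod_{z_a\in Z_l}(u-z_a),\qquad P=p_0p_1p_2p_3,\qquad n=\deg P,\\
r_i=p_jp_k,\qquad \ell_i=\deg r_i=m_j+m_k .
\end{gather*}
Note that $2m_0+\ell_1+\ell_2+\ell_3=2n$.

Let $W_\theta\subset W$ be the subspace of weight $\Lambda-\theta$.
Both $\g[t]$-subalgebras spanned by the Cartan and the positive currents act on
$v$ by scalars, and $\theta$ involves only $\alpha_0,\ldots,\alpha_3$. Hence
\[
F_d\cap W_\theta=\bigl(U(\n[t])_{\le d}\,v\bigr)\cap W_\theta .
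\]
So only the action of $\n[t]$ matters. We want to compute
\[
\chi(q):=\sum_{d\ge0}q^d\dim\,(F_d\cap W_\theta)/(F_{d-1}\cap W_\theta).
\]

\subsection{A module with a monomial basis}

For a dominant weight $\lambda$ let $\n_\lambda\subset\n$ be spanned by the
$f_\alpha$ with $(\lambda,\alpha)=0$, and put
$\wt V(\lambda)=U(\n)/U(\n)\n_\lambda$. Let
\[
\wt W=\wt V(\lambda_1)\otimes\cdots\otimes\wt V(\lambda_n),
\]
with the same evaluation parameters as $W$. We denote its cyclic vector again
by $v$, and define the filtration $\wt F_d$ and the weight space $\wt W_\theta$
as before.

The annihilator in $U(\n)$ of the highest weight vector of $V(\lambda)$ is the
left ideal generated by the $f_l^{(\lambda,\alpha_l)+1}$, $0\le l\le3$
(see \cite[\S21.4]{H}). Thus there is a surjection $\wt W_\theta\to W_\theta$,
which maps $\wt F_d\cap\wt W_\theta$ onto $F_d\cap W_\theta$.
The relations $f_i^2=0$ with $i\in I$ do not contribute to this weight.
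Therefore the kernel is spanned by the vectors
\begin{equation}\label{kernel}
f_1^{(a_1)}f_2^{(a_2)}f_3^{(a_3)}\bigl(f_0^{(a)}\bigr)^2v,\qquad
z_a\in Z_0,\quad 1\le a_1,a_2,a_3\le n .
\end{equation}

For $y\in\n$ define the current
\[
y(w)=\sum_{a=1}^n\frac{y^{(a)}}{w-z_a}=\sum_{e\ge0}(y\otimes t^e)\,w^{-e-1},
\]
where the last expression is the expansion at $w=\infty$.
Let $P_\alpha(w)$ be the product of $w-z_a$ over all $a$ with
$(\lambda_a,\alpha)>0$. Then $P_\alpha(w)f_\alpha(w)v$ is polynomial in $w$.
We write $P_R$ for $P_\alpha$ when $f_\alpha=X_R$. Explicitly,
\begin{equation}\label{table}
P_{\alpha_i}=r_i,\quad P_\emptyset=p_0,\quad
P_{\{i\}}=p_0r_i=P/p_i,\quad P_R=P_\theta=P\ \ (|R|\ge2).
\end{equation}
For $0\le b<\deg P_\alpha$ define $f_\alpha[b]\in\n[t]$ by
\[
f_\alpha\otimes\frac{P_\alpha(w)-P_\alpha(t)}{w-t}=\sum_b w^b f_\alpha[b].
\]
Thus $f_\alpha[b]$ is $f_\alpha$ times a monic polynomial of degree
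$\deg P_\alpha-1-b$. Order the $f_\alpha[b]$ totally, by increasing height of
$\alpha$. A \emph{monomial} is an ordered product $M$ of them. Its
\emph{length} is the number of factors, and $\deg M$ is the sum of their degrees.

\begin{lem}\label{PBW}
{\rm(i)} The vectors $Mv$ form a basis of $\wt W$, and those with
$\deg M\le d$ span $\wt F_d$.

{\rm(ii)} Modulo monomials of length less than $s$, the vector
$f_{\beta_1}(w_1)\cdots f_{\beta_s}(w_s)v$ equals
\[
\prod_{e=1}^s\Bigl(\sum_b\frac{w_e^{\,b}}{P_{\beta_e}(w_e)}\,
f_{\beta_e}[b]\Bigr)v,
\]
where the product is expanded as if all the factors commuted.
\end{lem}

\begin{proof}
The evaluation map $\n[t]\to\n^{\oplus n}$ is onto, and the preimage of
$\bigoplus_a\n_{\lambda_a}$ is the subalgebra
$\kk=\bigoplus_\alpha f_\alpha\otimes P_\alpha\C[t]$.
Hence $\wt W=U(\n[t])/U(\n[t])\kk$.
The $f_\alpha[b]$ and the $f_\alpha\otimes t^eP_\alpha$ together form a basis of
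$\n[t]$ compatible with the degree filtration. Applying the
Poincar\'e--Birkhoff--Witt theorem, with the elements of $\kk$ placed last, we
get (i). We also see that the graded space of $\wt W$ for the length filtration
is the symmetric algebra of $\n[t]/\kk$.

The operator $f_\alpha(w)$ is the action of $f_\alpha\otimes h(t)$, for any
polynomial $h$ with $h(z_a)=1/(w-z_a)$ for all $a$. Modulo $P_\alpha(t)$ we have
\[
h(t)\equiv\frac{P_\alpha(w)-P_\alpha(t)}{P_\alpha(w)(w-t)} .
\]
This gives (ii).
\end{proof}

The monomials of weight $-\theta$ are of the following $15$ types:
\begin{equation}\label{types}
\begin{gathered}
f_\theta,\qquad X_\emptyset X_I,\qquad X_iX_{jk},\qquad
f_iX_jX_k,\qquad f_iX_\emptyset X_{jk},\\
f_jf_kX_\emptyset X_i,\qquad f_1f_2f_3X_\emptyset X_\emptyset .
\end{gathered}
\end{equation}
Put $[m]=[m]_q=1+q+\cdots+q^{m-1}$. By Lemma \ref{PBW} and \eqref{table}, the
graded dimension of $\wt W_\theta$ is
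\begin{equation}\label{tildechi}
\begin{split}
\wt\chi(q)={}&[n]\Bigl(1+[m_0]+\sum_{i\in I}[n-m_i]\Bigr)\\
&+\sum_{i\in I}[\ell_i]\bigl([n-m_j][n-m_k]+[m_0][n]\bigr)\\
&+[m_0]\sum_{i\in I}[\ell_j][\ell_k][n-m_i]
+[\ell_1][\ell_2][\ell_3]\,\frac{[m_0][m_0+1]}{[2]} .
\end{split}
\end{equation}
It does not depend on $z$.

\subsection{Syzygies}

For an integer $D$ put
\[
{\rm Syz}_D=\Bigl\{(h_0,\ldots,h_3)\in\C[u]^4\ ;\
\sum_l h_lp_l=0,\ \ \deg h_l\le D-m_l\Bigr\}.
\]
The polynomials $p_l$ are monic and pairwise coprime, so they define a
surjection $\bigoplus_l\mathcal O(-m_l)\to\mathcal O$ of vector bundles on
$\mathbb P^1$. Its kernel has rank $3$ and degree $-n$, and therefore splits as
$\bigoplus_{i=1}^3\mathcal O(-\mu_i)$. Writing $(m)_+=\max(m,0)$, we have
\begin{equation}\label{mu}
\dim{\rm Syz}_D=\sum_{i=1}^3(D-\mu_i+1)_+,\qquad \mu_1+\mu_2+\mu_3=n .
\end{equation}
We call $\mu_1\le\mu_2\le\mu_3$ the \emph{syzygy degrees} of $p_0,\ldots,p_3$.

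Let $J_D\subset\C[u]/(p_0)$ be the image of
$\sum_{i\in I}p_i\,\C[u]_{\le D-m_i}$. The kernel of the map
$\bigoplus_{i\in I}\C[u]_{\le D-m_i}\to J_D$ is isomorphic to ${\rm Syz}_D$.
Hence
\begin{equation}\label{dimJ}
\dim J_D=\sum_{i=1}^3\bigl((D-m_i+1)_+-(D-\mu_i+1)_+\bigr).
\end{equation}
Since $p_1$ is invertible modulo $p_0$, we have
\begin{equation}\label{Jfull}
J_D=\C[u]/(p_0)\quad\text{for } D\ge n-1 .
\end{equation}

\section{Functional realization}

For $S\subset I$ consider the $\wt W_\theta$-valued rational function
\begin{equation}\label{BS}
B_S=\sum_{R\subset S}X_R(u)X_{S\setminus R}(u)
\prod_{i\notin S}f_i(x_i)\,v .
\end{equation}
Each term is a product of $5-|S|$ currents. Put
\begin{equation}\label{BN}
B=\sum_{S\subset I}\frac{B_S}{\prod_{i\in S}(x_i-u)},\qquad
N=p_0(u)^2\prod_{i\in I}(x_i-u)\,r_i(x_i)\cdot B .
\end{equation}
The function $B$ is a version of the weight function of \cite{SV}, in which the
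two variables attached to $\alpha_0$ are equal.
For $\phi\in\wt W_\theta^*$ put $N_\phi=\phi(N)$. We denote by
$\wt F_d^\perp\subset\wt W_\theta^*$ and $F_d^\perp\subset W_\theta^*$ the
annihilators of $\wt F_d\cap\wt W_\theta$ and $F_d\cap W_\theta$.

\begin{prop}\label{real}
{\rm(i)} $N_\phi$ is a polynomial in $u,x_1,x_2,x_3$, of degree at most
$\ell_i$ in $x_i$.

{\rm(ii)} The functional $\phi$ factors through $W_\theta$ if and only if
$p_0(u)$ divides $N_\phi$.

{\rm(iii)} If $\phi\in\wt F_{d-1}^\perp$, then $N_\phi$ has total degree at
most $2n-2-d$.
\end{prop}

\begin{proof}
The currents $f_i(x_i)$ commute, and $r_i(x_i)f_i(x_i)v$ is polynomial.
So $N$ is a polynomial divided by a power of $P(u)$. We have $B=O(x_i^{-1})$ as
$x_i\to\infty$, which gives the bound on the degree in $x_i$. To finish (i), we
must show that $N$ is regular at each $u=z_a$ when $x_1,x_2,x_3$ are generic.

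Let $\epsilon_1,\epsilon_2,\epsilon_3$ be commuting variables with
$\epsilon_i^2=0$, and write $\epsilon_R=\prod_{i\in R}\epsilon_i$. Put
\[
g=\prod_{i\in I}\bigl(1+\epsilon_if_i(x_i)\bigr),\qquad
Y=\sum_{R\subset I}\frac{\epsilon_R\,X_R(u)}{\prod_{i\in R}(x_i-u)} .
\]
Then $B$ is the coefficient of $\epsilon_I$ in $Y^2gv$. In terms of the
automorphisms $\gamma(w)=\exp\bigl(\sum_i\epsilon_i\ad f_i/(x_i-w)\bigr)$ we have
\[
Y=\sum_a\frac{(\gamma(u)f_0)^{(a)}}{u-z_a},\qquad
g^{-1}y^{(a)}g=(\gamma(z_a)^{-1}y)^{(a)} .
\]
Since
$(x_i-u)^{-1}-(x_i-z_a)^{-1}=(u-z_a)(x_i-u)^{-1}(x_i-z_a)^{-1}$,
it follows that $Y^2gv=g\widehat Y^2v$, where
\[
\widehat Y=g^{-1}Yg=\sum_a\sum_{R\subset I}
\frac{\epsilon_R\,(u-z_a)^{|R|-1}}{\prod_{i\in R}(x_i-u)(x_i-z_a)}\,X_R^{(a)} .
\]
Fix $a$ and write $\widehat Y=f_0^{(a)}/(u-z_a)+A$, with $A$ regular at $u=z_a$.
By \eqref{brackets}, the only term of $A$ which does not commute with
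$f_0^{(a)}$ is the one containing $X_I^{(a)}$, and its coefficient vanishes at
$u=z_a$. Therefore
\begin{equation}\label{polar}
\widehat Y^2v=\frac{(f_0^{(a)})^2v}{(u-z_a)^2}
+\frac{2Af_0^{(a)}v}{u-z_a}+(\text{regular at }u=z_a).
\end{equation}
If $z_a\notin Z_0$, then $f_0^{(a)}v=0$ and there is no pole.
If $z_a\in Z_0$, the pole is cancelled by $p_0(u)^2$. This proves (i).

For $z_a\in Z_0$, formula \eqref{polar} gives
\[
N\big|_{u=z_a}=p_0'(z_a)^2\prod_{i\in I}(x_i-z_a)r_i(x_i)\cdot
f_1(x_1)f_2(x_2)f_3(x_3)\bigl(f_0^{(a)}\bigr)^2v .
\]
As $a$ and $x_1,x_2,x_3$ vary, these vectors span the same space as the vectors
\eqref{kernel}. This proves (ii).

Let $\phi\in\wt F_{d-1}^\perp$, and multiply all the variables by a large number
$\tau$. Expanding the currents at infinity, we get
$\phi(B_S)=O(\tau^{-d-5+|S|})$, and hence $\phi(B)=O(\tau^{-d-5})$.
The factor in front of $B$ in \eqref{BN} has degree $2n+3$. This proves (iii).
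\end{proof}

Let $\E\subset\C[u,x_1,x_2,x_3]/(p_0(u))$ be the image of the polynomials of
degree at most $\ell_i$ in each $x_i$. Let $\E_D\subset\E$ be the image of those
among them which have total degree at most $D$. Define
\[
\Phi:\wt W_\theta^*\longrightarrow\E,\qquad \Phi(\phi)=N_\phi \bmod p_0 .
\]

\begin{cor}\label{dual}
For $d\ge0$ and $D=2n-2-d$ we have
\[
F_{d-1}^\perp=\wt F_{d-1}^\perp\cap\ker\Phi,\qquad
\Phi(\wt F_{d-1}^\perp)\subset\E_D .
\]
\end{cor}

It remains to determine the space $\Phi(\wt F_{d-1}^\perp)$.

\section{Gordon filtration}

For $S\subset I$ let
\[
\varphi_S:\E\longrightarrow\C[u,x_i\,(i\notin S)]/(p_0(u))
\]
be the substitution $x_i=u$ for all $i\in S$. Put
\[
\Gamma_s=\bigcap_{|S|>s}\ker\varphi_S,\qquad
0=\Gamma_{-1}\subset\Gamma_0\subset\Gamma_1\subset\Gamma_2\subset\Gamma_3=\E .
\]
In particular $\Gamma_2=\ker\varphi_I$. For $S\subset I$ and
$\bb=(b_0,(b_i)_{i\notin S})$ with $0\le b_0<m_0$ and $0\le b_i<\ell_i$, put
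\[
G_{S,\bb}=u^{b_0}\prod_{i\notin S}(x_i-u)\,x_i^{b_i} .
\]

\begin{lem}\label{basis}
The $G_{S,\bb}$ form a basis of $\E$. Those of degree at most $D$ span $\E_D$,
and those with $|S|\le s$ span $\Gamma_s$.
\end{lem}

\begin{proof}
The space $\E_D$ has a basis consisting of the monomials
$u^{b_0}x_1^{c_1}x_2^{c_2}x_3^{c_3}$ of degree at most $D$ with $b_0<m_0$ and
$c_i\le\ell_i$. In $\E$, the element $G_{S,\bb}$ equals
$u^{b_0}\prod_{i\notin S}x_i^{b_i+1}$ plus basis monomials of no larger total
degree and of smaller degree in the $x_i$. Every basis monomial arises in this
way exactly once. This proves the first two statements.

We have $\varphi_{S'}(G_{S,\bb})=0$ unless $S'\subset S$, and the elements
$\varphi_S(G_{S,\bb})$ for fixed $S$ are linearly independent. The third
statement follows by applying $\varphi_S$ to a linear combination, with $S$
of maximal size among the sets which occur in it.
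\end{proof}

By \eqref{BN},
\[
N=p_0(u)^2\sum_{S\subset I}B_S\prod_{i\in I}r_i(x_i)\prod_{i\notin S}(x_i-u),
\]
and each summand is polynomial in the $x_i$. After the substitution $x_i=u$
$(i\in S)$, only the summands indexed by sets containing $S$ survive.
Hence, if $\phi(B_{S'})=0$ for all $S'\supsetneq S$, then
\begin{equation}\label{restrict}
N_\phi\big|_{x_i=u\ (i\in S)}
=p_0(u)^2\prod_{i\in S}r_i(u)\prod_{i\notin S}(x_i-u)r_i(x_i)\cdot\phi(B_S).
\end{equation}
For $S=I$ there is no assumption, and the right hand side is $P(u)^2\phi(B_I)$.

The piece $\Gamma_3/\Gamma_2\simeq\C[u]/(p_0)$ carries an additional constraint.
Put
\[
\E'_D=\{G\in\E_D\ ;\ \varphi_I(G)\in J_D\}.
\]

\begin{prop}\label{upper}
For $d\ge0$ and $D=2n-2-d$ we have $\Phi(\wt F_{d-1}^\perp)\subset\E'_D$.
\end{prop}

\begin{proof}
Let $\phi\in\wt F_{d-1}^\perp$. By Corollary \ref{dual} and \eqref{restrict}, it
suffices to show that the class of $P^2\phi(B_I)$ lies in $J_D$.
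By \eqref{Jfull} we may assume $D\le n-2$, that is, $d\ge n$.
All the vectors $f_\theta^{(a)}v$ lie in $\wt F_{n-1}$, so they are killed by
$\phi$. In view of \eqref{brackets}, we may then interchange the two currents in
each term of $\phi(B_I)$:
\[
\phi(B_I)=2\sum_{|R|\le1}\phi\bigl(X_{I\setminus R}(u)X_R(u)v\bigr).
\]
Both $P(u)X_{I\setminus R}(u)$ and $P_R(u)X_R(u)v$ are polynomial in $u$.
So the term indexed by $R$, multiplied by $P^2$, is a polynomial divisible by
$P/P_R$. By \eqref{table}, this quotient is $p_i$ for $R=\{i\}$ and
$p_1p_2p_3$ for $R=\emptyset$. The term itself is $O(u^{-d-2})$ at infinity, so
this polynomial has degree at most $2n-d-2=D$.
\end{proof}

\section{Construction of matrix elements}

We now show that the inclusion in Proposition \ref{upper} is an equality.
Let $\{\phi_M\}$ be the basis of $\wt W_\theta^*$ dual to the basis $\{Mv\}$.
By Lemma \ref{PBW} (i), $\phi_M\in\wt F_{d-1}^\perp$ whenever $d\le\deg M$.

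For each $S\subsetneq I$ fix a subset $R\subset S$ such that $R$ and
$S\setminus R$ have at most one element each, and put $\pi=1$.
For $S=I$ we allow the three choices $R=\{i\}$, and put $\pi=p_i$.
In all cases \eqref{table} gives
\begin{equation}\label{pi}
p_0^2\prod_{i\in S}r_i=\pi\,P_RP_{S\setminus R} .
\end{equation}
Given $\bb$ as in Section 4, let $M=M(S,R,\bb)$ be the monomial with factors
\[
X_R[b_0],\qquad X_{S\setminus R}[0],\qquad f_i[b_i]\quad(i\notin S).
\]
It exists because $\deg P_R$ and $\deg P_{S\setminus R}$ are at least $m_0$.

\begin{lem}\label{lift}
Let $M=M(S,R,\bb)$. Then $\deg M=2n-2-\deg(\pi G_{S,\bb})$, and
\[
\Phi(\phi_M)\equiv c\,\pi\,G_{S,\bb}\pmod{\Gamma_{|S|-1}} .
\]
Here $c=1$ if $S=\emptyset$ and $b_0=0$, and $c=2$ otherwise.
\end{lem}

\begin{proof}
Write $|\bb|$ for the sum of the entries of $\bb$. The monomial $M$ has length
$5-|S|$. By \eqref{pi},
\[
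\deg M=2m_0+\ell_1+\ell_2+\ell_3-\deg\pi-(5-|S|)-|\bb| .
\]
Since $\deg G_{S,\bb}=3-|S|+|\bb|$, the first statement follows.

Apply Lemma \ref{PBW} (ii) to \eqref{BS}. If $|S'|>|S|$, then $B_{S'}$ involves
only monomials shorter than $M$. If $|S'|=|S|$ and $S'\ne S$, then the longest
monomials in $B_{S'}$ contain a different set of the generators $f_1,f_2,f_3$.
In both cases $\phi_M(B_{S'})=0$. For $S'=S$ we get
\[
\phi_M(B_S)=\frac{c\,u^{b_0}}{P_R(u)P_{S\setminus R}(u)}
\prod_{i\notin S}\frac{x_i^{b_i}}{r_i(x_i)} .
\]
By \eqref{restrict} and \eqref{pi}, the difference
$\Phi(\phi_M)-c\pi G_{S,\bb}$ is killed by $\varphi_{S'}$ for all $S'$ with
$|S'|\ge|S|$.
\end{proof}

\begin{prop}\label{image}
For $d\ge0$ and $D=2n-2-d$ we have $\Phi(\wt F_{d-1}^\perp)=\E'_D$.
Moreover
\begin{equation}\label{dimE}
\dim\E'_D=\dim(\E_D\cap\Gamma_2)+\dim J_D .
\end{equation}
\end{prop}

\begin{proof}
If $\deg(\pi G_{S,\bb})\le D$, then $M=M(S,R,\bb)$ has degree at least $d$.
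Hence $\phi_M\in\wt F_{d-1}^\perp$ and $\Phi(\phi_M)\in\E_D$.
Using Lemmas \ref{basis} and \ref{lift}, we see by induction on $s=0,1,2$ that
$\Phi(\wt F_{d-1}^\perp)$ contains $\E_D\cap\Gamma_s$.

The space $J_D$ is spanned by the classes of $p_iu^{b_0}$ with $b_0<m_0$ and
$m_i+b_0\le D$, because reduction modulo $p_0$ does not raise degrees.
Lemma \ref{lift} with $S=I$ shows that these classes lie in
$\varphi_I(\Phi(\wt F_{d-1}^\perp))$. Together with Proposition \ref{upper},
this proves both statements.
\end{proof}

\section{Fermionic formula}

We collect the contributions of the graded pieces. Put
\[
h(s)=\sum_{D\ge0}s^D\bigl(\dim\E'_D-\dim\E'_{D-1}\bigr).
\]
By Lemma \ref{basis}, the subspace $\Gamma_2$ contributes
\[
[m_0]_s\sum_{S\subsetneq I}\ \prod_{i\notin S}s\,[\ell_i]_s
=[m_0]_s\Bigl(\prod_{i\in I}[\ell_i+1]_s-1\Bigr).
\]
Adding the contribution of $J_D$ from \eqref{dimJ}, we obtain
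\begin{equation}\label{h}
h(s)=[m_0]_s\Bigl(\prod_{i\in I}[\ell_i+1]_s-1\Bigr)
+\sum_{i=1}^3\frac{s^{m_i}-s^{\mu_i}}{1-s} .
\end{equation}
This is a polynomial of degree at most $2n-2$, since $\E'_{2n-2}=\E$.
Corollary \ref{dual} and Proposition \ref{image} give
\[
\dim F_{d-1}^\perp=\dim\wt F_{d-1}^\perp-\dim\E'_{2n-2-d} .
\]
Subtracting from this the same equality for $d+1$, we arrive at the character
formula.

\begin{thm}\label{character}
For any pairwise distinct parameters, the graded dimension of the subspace of
weight $\Lambda-\theta$ in the fusion product of $m_l$ copies of $V_l$
$(l=0,1,2,3)$ is
\[
\chi(q)=\wt\chi(q)-q^{2n-2}\,h(q^{-1}).
\]
Here $\wt\chi$ is given by \eqref{tildechi}, $h$ is given by \eqref{h}, and
$\mu_1,\mu_2,\mu_3$ are the syzygy degrees of $p_0,p_1,p_2,p_3$.
In particular, for fixed $m_0,\ldots,m_3$ the graded character of the fusion
product determines the syzygy degrees.
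\end{thm}

\noindent{\it Example.}
Let $\g=\mathfrak{so}_8$, $m_0=2$ and $m_1=m_2=m_3=0$. Then $V_0$ is the adjoint
module, $\Lambda-\theta=\theta$, and the syzygy degrees are $(0,0,2)$. We get
$\wt\chi=5+9q+4q^2$ and $h=1+s$, so that $\chi=5+8q+3q^2$. Accordingly, the
weight $\theta$ has multiplicity $16$ in $\g\otimes\g$ and multiplicity $8$ in
$\Lambda^2\g$.

\section{Dependence on the parameters}

\subsection{The graded character}

Take $m_0=m_1=m_2=m_3=2$. The four quadratic polynomials $p_l$ are pairwise
coprime, so their linear span has dimension $2$ or $3$. Both cases occur.
For
\begin{equation}\label{special}
(p_0,p_1,p_2,p_3)=(u^2-1,\ u^2-4,\ u^2-9,\ u^2-16)
\end{equation}
the dimension is $2$. It becomes $3$ if the parameter $-4$ is replaced by $5$.

\begin{thm}\label{eight}
Let $\delta\in\{2,3\}$ be the dimension of the span of $p_0,\ldots,p_3$.
The multiplicity of $V(\Lambda-\theta)$ in degree $12$ of
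\[
V_0*V_0*V_1*V_1*V_2*V_2*V_3*V_3\,(z)
\]
is $7-\delta$. Thus the graded character of this fusion product depends on $z$.
\end{thm}

\begin{proof}
We have ${\rm Syz}_1=0$ and $\dim{\rm Syz}_2=4-\delta$. By \eqref{mu}, the
syzygy degrees are $(2,3,3)$ for $\delta=3$ and $(2,2,4)$ for $\delta=2$.
Since $n=8$ and $\ell_i=4$, formulas \eqref{tildechi} and \eqref{h} give
\[
\wt\chi(q)=3q^{13}+15q^{12}+(\text{lower terms}),\qquad
h(s)=3s+(8+\delta)s^2+O(s^3).
\]
By Theorem \ref{character},
$\chi(q)=(7-\delta)q^{12}+(\text{lower terms})$.

It remains to see that the vectors of weight $\Lambda-\theta$ and degree $12$
are highest weight vectors for $\g$. The largest degrees of the generators
$f_i[b]$, $X_\emptyset[b]$, $X_i[b]$ and $X_R[b]$ $(|R|\ge2)$ are $3,1,5$ and $7$.
The monomials of weight $-\theta+\alpha_0$ are of types
$f_1f_2f_3X_\emptyset$, $f_jf_kX_i$, $f_iX_{jk}$ and $X_I$.
Those of weight $-\theta+\alpha_i$ are of types
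$X_jX_k$, $X_\emptyset X_{jk}$, $f_kX_\emptyset X_j$ and
$f_jf_kX_\emptyset X_\emptyset$. All of them have degree at most $11$.
So for every simple root $\alpha$, the fusion product has no vector of weight
$\Lambda-\theta+\alpha$ in degree $12$.
\end{proof}

The case $\delta=2$ admits an independent check. For the parameters
\eqref{special}, the permutation which exchanges the two copies of each $V_l$
fixes $v$ and transforms $t$ into $-t$. So it acts on $F_d/F_{d-1}$ by $(-1)^d$,
and its trace on $W_\theta$ is $\chi(-1)$. This trace is zero, because $\theta$
is not twice an element of the root lattice. Theorem \ref{character} indeed
gives $\chi(-1)=0$ for the syzygy degrees $(2,2,4)$. For the generic degrees
$(2,3,3)$ it gives $\chi(-1)=-2$.

\subsection{The isomorphism class}

Now take $m_0=m_1=m_2=m_3=1$, and let $z_l$ be the parameter of $V_l$.
The syzygy degrees are $(1,1,2)$ for all $z$, and
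\[
\chi(q)=14+32q+41q^2+35q^3+15q^4+2q^5 .
\]
Nevertheless the module depends on $z$. Consider the following elements of
degree $5$ in $U(\n[t])$:
\[
y_i=(X_i\otimes t^2)(X_{jk}\otimes t^3),\qquad i\in I .
\]

\begin{prop}\label{relation}
The element $\sum_{i\in I}\kappa_iy_i$ annihilates the cyclic vector of
$V_0*V_1*V_2*V_3\,(z)$ if and only if $(\kappa_1,\kappa_2,\kappa_3)$ is a
multiple of $(z_1-z_0,\ z_2-z_0,\ z_3-z_0)$.
\end{prop}

\begin{proof}
We use the results above with $n=4$, $d=5$ and $D=1$.
By \eqref{table} and \eqref{types}, there are six monomials of weight $-\theta$
and degree at least $5$. They are $M_i=X_i[0]X_{jk}[0]$, and the monomials
$M_i'$ with factors $f_i[0],X_j[0],X_k[0]$. Thus the elements of
$\wt F_4^\perp$ are
\[
\phi=\sum_{i\in I}\bigl(c_i\phi_{M_i}+c_i'\phi_{M_i'}\bigr).
\]
Since $y_iv-M_iv\in\wt F_4$, we have $\phi(y_iv)=c_i$.

By Lemma \ref{basis}, $\E_1\cap\Gamma_1=0$, and the $x_i-u$ form a basis of
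$\E_1\cap\Gamma_2$. We have $\C[u]/(p_0)=\C$, with $u=z_0$. Lemma \ref{lift} gives
\[
\Phi(\phi_{M_i'})=2(x_i-u),\qquad
\varphi_I\bigl(\Phi(\phi_{M_i})\bigr)=2(z_0-z_i).
\]
Therefore, for given $c_1,c_2,c_3$, one can choose the $c_i'$ so that
$\Phi(\phi)=0$ if and only if $\sum_ic_i(z_i-z_0)=0$.
By Corollary \ref{dual}, the vector $\sum_i\kappa_iy_iv\in W_\theta$ lies in
$F_4$ if and only if $\sum_i\kappa_ic_i=0$ for all such $c_1,c_2,c_3$.
\end{proof}

\begin{thm}\label{four}
The $\g[t]$-modules $V_0*V_1*V_2*V_3\,(z)$ and $V_0*V_1*V_2*V_3\,(z')$ are
isomorphic if and only if there are $\xi\in\C^\times$ and $\eta\in\C$ such that
$z_l'=\xi z_l+\eta$ for $l=0,1,2,3$.
\end{thm}

\begin{proof}
In both modules the subspace of weight $\Lambda$ is the line spanned by the
cyclic vector. If the modules are isomorphic, the cyclic vectors therefore have
the same annihilator. By Proposition \ref{relation}, the vectors
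$(z_i-z_0)_{i\in I}$ and $(z_i'-z_0')_{i\in I}$ are proportional.

Conversely, the substitution $t\mapsto\xi t+\eta$ does not change the filtration
$F_d$. On the graded space it multiplies the action of $y\otimes t^e$ by $\xi^e$.
Multiplication by $\xi^d$ in degree $d$ is the required isomorphism.
\end{proof}

The fusion product is defined in the same way for graded cyclic
$\g[t]$-modules, with $t$ shifted to $t+z_a$ in the $a$-th factor \cite{FL}.
Any two pairs of distinct points are related by an affine transformation.
So, by the second half of the last proof and the gradings on the factors, the
product of two graded modules does not depend on the parameters. Consequently
only finitely many isomorphism classes can be obtained from $V_0,\ldots,V_3$ by
fusing two factors at a time, while Theorem \ref{four} gives a two-parameter
family.

\begin{cor}\label{assoc}
For all $z$ outside finitely many orbits of the affine group, the module
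$V_0*V_1*V_2*V_3\,(z)$ is not isomorphic to any iterated two-factor fusion
product of $V_0,V_1,V_2,V_3$, in any order and with any bracketing.
\end{cor}

\section{Discussion}

The modules $V_1,V_2,V_3$ are not Kirillov--Reshetikhin modules, so the examples
do not conflict with \cite{AK,DK,N}. Theorem \ref{eight} shows that the
fermionic formulas of those papers have no extension to arbitrary irreducible
modules which involves only the highest weights and is valid for all $z$.
Theorem \ref{four} shows that there is no presentation by generators and
relations of this kind, even for generic $z$.

The trivalent node enters through the three products $X_iX_{jk}$. Each of them
can be killed by a choice of highest weight which leaves the other two alive.
In type $A_3$ the corresponding relation has only the two terms $X_1X_2$ and
$X_\emptyset X_{12}$. For any highest weights $P_\emptyset P_{\{1,2\}}$ divides
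$P_{\{1\}}P_{\{2\}}$, so the Pad\'e problem becomes a divisibility condition.
Our construction therefore does not apply in types $A$, $B$, $C$, $F$ and $G$,
and we do not know whether the conjecture holds for them. We also do not know
whether a counterexample with three irreducible factors exists.

\begin{thebibliography}{FJMMT}

\bibitem[AK]{AK}
E. Ardonne and R. Kedem,
{\it Fusion products of Kirillov--Reshetikhin modules and fermionic
multiplicity formulas},
J. Algebra {\bf 308} (2007), 270--294.

\bibitem[BK]{BK}
L. Barth and D. Kus,
{\it Graded decompositions of fusion products in rank $2$},
Kyoto J. Math. {\bf 62} (2022).

\bibitem[CL]{CL}
V. Chari and S. Loktev,
{\it Weyl, Demazure and fusion modules for the current algebra of
$\mathfrak{sl}_{r+1}$},
Adv. Math. {\bf 207} (2006), 928--960.

\bibitem[CV]{CV}
V. Chari and R. Venkatesh,
{\it Demazure modules, fusion products and $Q$-systems},
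Comm. Math. Phys. {\bf 333} (2015), 799--830.

\bibitem[DK]{DK}
P. Di Francesco and R. Kedem,
{\it Proof of the combinatorial Kirillov--Reshetikhin conjecture},
Int. Math. Res. Not. (2008), rnn006.

\bibitem[FF]{FF}
B. Feigin and E. Feigin,
{\it $q$-characters of the tensor products in $\mathfrak{sl}_2$-case},
Mosc. Math. J. {\bf 2} (2002), 567--588.

\bibitem[FJMMT]{FJMMT}
B. Feigin, M. Jimbo, T. Miwa, E. Mukhin and Y. Takeyama,
{\it Fermionic formulas for $(k,3)$-admissible configurations},
Publ. Res. Inst. Math. Sci. {\bf 40} (2004), 125--162.

\bibitem[FL]{FL}
B. Feigin and S. Loktev,
{\it On generalized Kostka polynomials and the quantum Verlinde rule},
Amer. Math. Soc. Transl. Ser. 2, {\bf 194} (1999), 61--79; math.QA/9812093.

\bibitem[FoL]{FoL}
G. Fourier and P. Littelmann,
{\it Weyl modules, Demazure modules, KR-modules, crystals, fusion products and
limit constructions},
Adv. Math. {\bf 211} (2007), 566--593.

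\bibitem[FS]{FS}
B. Feigin and A. Stoyanovsky,
{\it Functional models for representations of current algebras and
semi-infinite Schubert cells},
Funct. Anal. Appl. {\bf 28} (1994), 55--72.

\bibitem[H]{H}
J. E. Humphreys,
{\it Introduction to Lie algebras and representation theory},
Graduate Texts in Mathematics {\bf 9}, Springer, 1972.

\bibitem[N]{N}
K. Naoi,
{\it Tensor products of Kirillov--Reshetikhin modules and fusion products},
Int. Math. Res. Not. (2017), 5667--5709.

\bibitem[SV]{SV}
V. Schechtman and A. Varchenko,
{\it Arrangements of hyperplanes and Lie algebra homology},
Invent. Math. {\bf 106} (1991), 139--194.

\end{thebibliography}

\end{document}
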